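\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\bN}{\mathbf N}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tG}{\widetilde\Gamma}

\title{Torelli groups and the Johnson filtration:\\ homological finiteness in a stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The theorem of Madsen and Weiss describes the homology of the mapping class group in a stable range. For the Torelli group the corresponding problem begins with a question of finiteness. We prove that the Torelli group of genus $g$ is of type $\FP_k$ for $k$ up to a constant multiple of $g$. We also prove that each term of the Johnson filtration is of type $\FP_k$ in large genus. The proof uses connectivity theorems of Minahan and Putman, bounded generation of the symplectic group, and stability for the symplectic $K_2$ of an infinite product of copies of $\ZZ$.
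\end{abstract}

\tableofcontents

\section{Introduction: Results and methods}

\subsection{Main result}

Let $\Sigma_g$ be a compact connected oriented surface of genus $g$ with one boundary circle, and let $\Gamma_g$ be its mapping class group. The action on $H=H_1(\Sigma_g;\ZZ)$ gives an extension
\[ 1\longrightarrow I_g\longrightarrow \Gamma_g\stackrel{f}{\longrightarrow}\Sp_{2g}(\ZZ)\longrightarrow 1 \]
whose kernel is the Torelli group. The groups $\Gamma_g$ and $\Sp_{2g}(\ZZ)$ have classifying spaces of finite type \cite{Harer,BS}. Their stable rational cohomology is known from the work of Madsen and Weiss \cite{MW} and of Borel \cite{Borel}. Building on these calculations, Kupers and Randal-Williams \cite{KRW} determined the algebraic part of the stable rational cohomology of $I_g$, on the assumption that this cohomology is finite dimensional. Such an assumption is needed because $BI_g$ is an infinite covering of moduli space and inherits no finiteness from it.

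Johnson \cite{J1} proved that $I_g$ is finitely generated for $g\ge3$. The question of finiteness properties beyond this is an old one \cite[Problem 2.9]{Kirby}. Bestvina, Bux and Margalit \cite{BBM} showed that for a closed surface the homology in degree $3g-5$ is not finitely generated. In the other direction, Minahan and Putman \cite{MP} calculated the second rational homology in large genus. Recently Gaifullin \cite{Gaifullin} proved that the integral homology of the Torelli group is finitely generated in degrees up to $g-2$.

These positive results on higher homology concern constant coefficients. A group $G$ is of \emph{type $\FP_k$} if the trivial module $\ZZ$ has a free resolution over $\ZZ G$ which is finitely generated in degrees $\le k$. This is a much stronger property: it controls homology with all coefficients, and it passes to subgroups of finite index.

\begin{thm}\label{main}
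There is a constant $a$ such that $I_g$ is of type $\FP_k$ whenever $k\ge1$ and $g\ge ak$.
\end{thm}

By \cite{BBM}, a linear range is the best possible. Now let $I_g=I_g^{(1)}\supset I_g^{(2)}\supset\cdots$ be the lower central series. The $c$-th term of the Johnson filtration contains $I_g^{(c)}$, and for $c=2$ it is the Johnson kernel.

\begin{thm}\label{johnson}
With the same $a$, every subgroup of $I_g$ containing $I_g^{(c)}$ is of type $\FP_k$ whenever $k\ge1$ and $g\ge ack^2$.
\end{thm}

The case $k=1$ is due to Ershov and He \cite{EH} and to Church, Ershov and Putman \cite{CEP}. Both theorems hold for closed surfaces as well. Indeed, capping the boundary divides $I_g$ by the fundamental group of the unit tangent bundle, which is of type $\FP_\infty$.

\begin{cor}
Let $g\ge ack^2$ and let $L$ have finite index in the $c$-th term of the Johnson filtration. If $A$ is an $L$-module which is finitely generated over $\ZZ$, then $H_i(L;A)$ and $H^i(L;A)$ are finitely generated for $i\le k$. For $c=1$ it is enough that $g\ge ak$. \qed
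\end{cor}

For $k=2$, theorem \ref{main} says that the relation module of $I_g$ is finitely generated. This is the homological form of finite presentability. We do not prove finite presentability itself, which for general groups is a stronger property \cite{BB}. If $I_g$ is finitely presented and $g\ge ak$, then theorem \ref{main} gives it a classifying space with finite $k$-skeleton.

\subsection{An algebraic formulation}\label{formulation}

We drop the index $g$ and write $Q=\Sp_{2g}(\ZZ)$ and $R=\ZZ I$. Suppose that $I$ is of type $\FP_j$, where $j\ge1$. Choose a free resolution $F_*\to\ZZ$ by left $R$-modules with $F_0,\dots,F_j$ finitely generated, and put
\[ P=\ker(F_j\to F_{j-1})=\partial F_{j+1}. \]
To pass from $\FP_j$ to $\FP_{j+1}$ we must show that $P$ is finitely generated. Call a subset of $P$ \emph{small} if it lies in a finitely generated submodule.

For $\gamma\in\Gamma$, an additive map $\varphi$ of $R$-modules is \emph{$\gamma$-linear} if $\varphi(rx)=(\gamma r\gamma^{-1})\varphi(x)$. A \emph{lift} of $\gamma$ is a $\gamma$-linear chain map $F_*\to F_*$ over the identity of $\ZZ$. Lifts exist and can be composed, and multiplication by $i\in I$ is a lift of $i$. A lift restricts to an endomorphism of $P$ which takes submodules to submodules and small sets to small sets.

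Two lifts of $\gamma$ differ on $P$ by a map with small image. So $\Gamma$ acts on $P$ up to small errors. The difficulty is that infinitely many small errors need not add up to a small one.

\subsection{Outline of proof}

In section \ref{lifts} we show that $P$ is generated by the images of one small set under all words in the lifts of generators of $\Gamma$. We then show that powers of a single Dehn twist move a small set only within a small set. The same follows for the unipotent subgroups of $Q$ generated by two root subgroups.

Since $Q$ is boundedly generated by root subgroups, one can then choose lifts $\psi_\gamma$ of all $\gamma\in\Gamma$ which together take small sets to small sets. This does not yet control arbitrary words, because the $\psi_\gamma$ need not be multiplicative up to a \emph{common} small error. In section \ref{extension} we identify the discrepancy. It lies in a central subgroup $K$ which is a quotient of the symplectic $K_2$ of the ring $\prod_{\mathbb N}\ZZ$.

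By stability for $K_2$, the elements of $K$ can be supported on a subsurface of bounded genus. In section \ref{action} this is used twice. It shows that $K$ acts trivially on the cycles which come from the complement of such a subsurface, and that it acts trivially modulo those cycles. Theorem \ref{main} follows. Theorem \ref{johnson} is deduced in section \ref{series}.

The idea of combining the complex of homologous curves with bounded generation is Gaifullin's \cite{Gaifullin}. He applied it to $H_k(I;\ZZ)$, on which $Q$ really acts, so that no discrepancy arises. We do not use his theorem. The vanishing of Novikov homology by means of central elements in stabilizers is familiar from \cite{MMV}. Enlarging the ring to encode uniform bounds is in the spirit of Carter, Keller and Paige \cite{WM}. The Zariski density argument in section \ref{series} comes from \cite{CEP}.

\section{Curves, subsurfaces and the Steinberg group}

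This section states the main results that we quote.

\subsection{Homologous curves}

Let $\widehat\Sigma$ be obtained from $\Sigma_g$ by capping the boundary, and let $x\in H$ be primitive. The vertices of the simplicial complex $\cC_x$ are the isotopy classes of oriented simple closed curves on $\widehat\Sigma$ in the class $x$. Vertices span a simplex if they have disjoint representatives. Hatcher and Margalit \cite{HM} proved that $\cC_x$ is connected for $g\ge3$.

\begin{thm}[Minahan \cite{Minahan}]\label{minahan}
The reduced integral homology of $\cC_x$ vanishes in degrees $\le g-3$.
\end{thm}

\subsection{Tethered subsurfaces}\label{tethers}

Fix an interval in $\partial\Sigma_g$. A \emph{tethered subsurface} of genus $h$ is an orientation preserving embedding of $\Sigma_h$ in the interior of $\Sigma_g$, together with an arc in its complement joining the base point of $\partial\Sigma_h$ to the interval. The isotopy classes of these are the vertices of a complex $\cT_h$, whose simplices are the collections with disjoint representatives.

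The group $\Gamma$ is transitive on the vertices. The stabilizer of a $p$-simplex fixes its vertices and is the mapping class group $\Gamma_{g-(p+1)h}$ of the complement. It meets $I$ in $I_{g-(p+1)h}$. Its image in $Q$ is the symplectic group of the orthogonal complement of the homology of the subsurfaces.

For a homomorphism $\mu\colon H\to\ZZ^r$, let $\cT_h(\mu)$ be the full subcomplex on the subsurfaces whose homology is annihilated by $\mu$. We use a weak form of a theorem of Putman.

\begin{thm}[Putman \cite{Putman}]\label{putman}
For $r\ge0$ and $h\ge 1$, the complex $\cT_h(\mu)$ is $j$-connected if $g\ge10(h+r)(j+2)$.
\end{thm}

\subsection{The Steinberg group}

Fix a symplectic basis of $H$, and let $\Phi_g$ be the root system of type $C_g$. Each root $\alpha$ determines a subgroup $X_\alpha\cong\ZZ$ of $Q$. Write $t_x$ for the transvection along $x$. If $\alpha$ is long, $X_\alpha$ is generated by some $t_u$. If $\alpha$ is short, it is generated by some $t_{u+v}t_u^{-1}t_v^{-1}$. Here $u$ and $v$ are distinct orthogonal basis vectors.

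For a commutative ring $A$, the Steinberg group $\St(\Phi_g,A)$ has generators $x_\alpha(b)$ with $b\in A$. The relations are additivity in $b$ and the Chevalley commutator formula for each pair of roots $\alpha\ne-\beta$. The kernel of $\St(\Phi_g,A)\to\Sp_{2g}(A)$ is $K_2(\Phi_g,A)$.

\begin{thm}[Tavgen \cite{Tavgen}]\label{tavgen}
For $g\ge2$ there is a finite sequence of roots such that $Q=X_{\alpha_1}X_{\alpha_2}\cdots X_{\alpha_l}$.
\end{thm}

\begin{thm}[Stein \cite{Stein}; for centrality see also \cite{Lavrenov}]\label{stein}
There is an integer $m\ge3$ with the following property. If $A$ is a commutative ring of stable rank at most $2$ and $g>m$, then $K_2(\Phi_m,A)\to K_2(\Phi_g,A)$ is onto, and $K_2(\Phi_g,A)$ is central in $\St(\Phi_g,A)$.
\end{thm}

Any product of copies of $\ZZ$ has stable rank at most $2$, since the condition can be checked in each coordinate.

\medskip
We take $a=60m$ and prove theorem \ref{main} by induction on $k$. The case $k=1$ is Johnson's theorem. \emph{In sections \ref{lifts}--\ref{action} we assume theorem \ref{main} for all $k\le j$, and we fix $g\ge a(j+1)$.} The notation of section \ref{formulation} is in force.

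\section{Lifts and tame subgroups}\label{lifts}

\subsection{Generators for the module of cycles}

\begin{lem}\label{homotopy}
\textup{(i)} If $\varphi,\varphi'$ are lifts of the same element, then $(\varphi-\varphi')(P)$ is small.

\textup{(ii)} Let $J\subset I$ have a free resolution $D_*$ with $D_j$ finitely generated, and let $Z=\ker(D_j\to D_{j-1})$. If $\iota,\iota'\colon D_*\to F_*$ are $J$-linear chain maps over the identity of $\ZZ$, then $(\iota-\iota')(Z)$ is small.
\end{lem}

\begin{proof}
In both cases there is a chain homotopy $h$ with the same linearity as the two maps. On $j$-cycles their difference is $\partial h$. Its values lie in the submodule of $P$ generated by the finitely many elements $\partial h(e)$, where $e$ runs through a basis in degree $j$.
\end{proof}

Fix a finite set generating $\Gamma$ as a monoid, and a lift $\varphi_s$ of each generator $s$. Since $P$ is countable, we can also fix finitely generated submodules $P^1\subset P^2\subset\cdots$ with union $P$.

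\begin{prp}\label{generate}
There is a small set $P_0$ such that no proper submodule of $P$ contains $P_0$ and is invariant under all the $\varphi_s$.
\end{prp}

\begin{proof}
Let $N_l$ be the quotient of $P$ by the smallest invariant submodule containing $P^l$. The direct limit of the $N_l$ is zero. The group $\Gamma$ is finitely presented and $I$ is finitely generated. So by lemma \ref{homotopy}, for large $l$ the $\varphi_s$ define an action of $\Gamma$ on $N_l$ which extends the given action of $I$.

The projection $P\to N_l$ represents a class $u_l\in H^{j+1}(I;N_l)$. This class is $Q$-invariant, because $\Gamma$ acts on $N_l$ through lifts. Consider the direct limit of the spectral sequences
\[ H^p(Q;H^q(I;N_l))\Longrightarrow H^{p+q}(\Gamma;N_l). \]
For $q\le j$ the limit of the groups $H^q(I;N_l)$ is zero, as $F_q$ is finitely generated. Since $Q$ is of type $\FP_\infty$, the rows $q\le j$ vanish in the limit. Since $\Gamma$ is of type $\FP_\infty$, so does the abutment. Therefore the limit of $H^0(Q;H^{j+1}(I;N_l))$ is zero, and $u_l=0$ for some $l$.

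This means that the surjection $P\to N_l$ extends to $F_j$. So $N_l$ is finitely generated over $R$, and $N_{l'}=0$ for some $l'$. Take $P_0=P^{l'}$.
\end{proof}

\subsection{Tame subgroups}

\begin{dfn}
Let $U\subset Q$ be a finitely generated subgroup. Choose $\gamma_1,\dots,\gamma_r\in\Gamma$ whose images generate $U$ as a monoid, and choose lifts $\varphi_1,\dots,\varphi_r$. We call $U$ \emph{tame} if every small set lies in a small submodule invariant under $\varphi_1,\dots,\varphi_r$.
\end{dfn}

Every $\gamma\in f^{-1}(U)$ has the form $i\,w(\gamma_1,\dots,\gamma_r)$, with $i\in I$ and $w$ a word. Any lift of $\gamma$ differs from $i\,w(\varphi_1,\dots,\varphi_r)$ by a map with small image. It therefore preserves every invariant submodule which contains that image. It follows that tameness is independent of the choices, and that it passes to finitely generated subgroups.

\begin{lem}\label{normalize}
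If $U$ and $\langle q\rangle$ are tame and $q$ normalizes $U$, then $\langle U,q\rangle$ is tame.
\end{lem}

\begin{proof}
Let $\varphi_\pm$ be lifts of elements over $q^{\pm1}$. For each index $b$ and each sign there are $i\in I$ and a word $w$ such that
\[ \varphi_\pm\varphi_b-i\,w(\varphi_1,\dots,\varphi_r)\varphi_\pm \]
has small image. Choose a small submodule $P_1$ which is invariant under $\varphi_\pm$ and contains these images and a given small set. The submodule $P_2$ generated by $P_1$ under $\varphi_1,\dots,\varphi_r$ is small. Induction on the length of words in the $\varphi_b$ shows that $\varphi_\pm(P_2)\subset P_2$.
\end{proof}

\subsection{Transvections}

\begin{prp}\label{transvection}
For every primitive $x\in H$, the group $\langle t_x\rangle$ is tame.
\end{prp}

\begin{proof}
Let $T$ be the Dehn twist about a curve in the class $x$, or its inverse. Put $G=\langle I,T\rangle$, so that $G/I\cong\ZZ$. Let $M$ be the right $\ZZ G$-module of formal series
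\[ \sum_{n\le n_0}T^nr_n,\qquad r_n\in R, \]
where $n_0$ depends on the series.

We first show that $H_{j+1}(G;M)=0$. The group $G$ acts on $\cC_x$. Since $j+1\le g-2$, theorem \ref{minahan} shows that the equivariant homology $H_{j+1}^G(\cC_x;M)$ maps onto $H_{j+1}(G;M)$. So it is enough to show that the stabilizer $G_\sigma$ of each simplex has no homology with coefficients in $M$, twisted by the orientation of $\sigma$.

Let $B\subset I$ be the kernel of the map to the mapping class group of $\widehat\Sigma$. It is of type $\FP_\infty$ and acts trivially on $\cC_x$. Represent the curves of $\sigma$ disjointly in $\Sigma_g$, and let $z$ be the product of the twists about them, in the same direction as $T$. Then $z$ fixes the vertices of $\sigma$, is central in $G_\sigma/B$, and is congruent to a positive power of $T$ modulo $I$.

Calculate $H_*(B;M)$ with a resolution of finite type. On each chain group $M^r$, the element $z$ acts by a matrix with entries in $z^{-1}\ZZ B$. This lowers the degree in $T$, so $1-z$ is invertible by the geometric series. The Wang sequence gives $H_*(\langle B,z\rangle;M)=0$. As $\langle B,z\rangle$ is normal in $G_\sigma$ and preserves the orientation of $\sigma$, the required vanishing follows.

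The Wang sequence of $I\subset G$ now shows that $T-1$ is injective on $H_j(I;M)$. Let $\varphi$ be a lift of $T$. The action of $T$ on $H_j(I;M)$ is induced by $y\otimes e\mapsto yT^{-1}\otimes\varphi(e)$. For $p\in P$ form the cycle
\[ \zeta=\sum_{n\ge0}T^{-n}\otimes\varphi^n(p)\ \in\ M\otimes_RF_j. \]
This makes sense because $F_j$ is finitely generated and free. We have $\zeta-T\zeta=1\otimes p$, which is a boundary. Hence $\zeta$ is a boundary. That is, $\zeta$ is a finite sum $\sum_b y_b\otimes p_b$ with $y_b\in M$ and $p_b\in P$. Comparing coefficients, we find that every $\varphi^n(p)$ lies in $\sum_bRp_b$.

Finally let $\varphi_+,\varphi_-$ be lifts of the twist and of its inverse. Let $P_1$ be any finitely generated submodule containing the images of $\varphi_+\varphi_--1$ and $\varphi_-\varphi_+-1$. Then $\sum_{n\ge0}(\varphi_+^nP_1+\varphi_-^nP_1)$ is invariant under both lifts. It is small by the preceding paragraph.
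\end{proof}

For roots $\alpha\ne-\beta$, let $U_{\alpha\beta}$ be generated by the root subgroups $X_{p\alpha+q\beta}$ with $p,q\ge0$. It is a finitely generated nilpotent group.

\begin{cor}\label{roots}
The groups $X_\alpha$ and $U_{\alpha\beta}$ are tame.
\end{cor}

\begin{proof}
Each $X_\alpha$ lies in a group generated by at most three commuting transvections. So it is tame by proposition \ref{transvection} and lemma \ref{normalize}. For $U_{\alpha\beta}$, adjoin the root subgroups in order of decreasing $p+q$ and apply lemma \ref{normalize} at each step.
\end{proof}

\section{A central extension}\label{extension}

\subsection{Bounded families}

Let $\bN$ be a countably infinite set.

\begin{dfn}
A \emph{family} is a collection $(\gamma_n,\varphi_n)_{n\in\bN}$ in which $\varphi_n$ is a lift of $\gamma_n\in\Gamma$. It is \emph{bounded} if $\bigcup_n\varphi_n(A)$ is small for every small $A\subset P$. Two families over the same $(\gamma_n)$ are \emph{equivalent} if $\bigcup_n(\varphi_n-\varphi_n')(P)$ is small.
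\end{dfn}

Composition of bounded families respects equivalence. So the equivalence classes of bounded families form a monoid $\cB$, with a homomorphism to $\Gamma^\bN$. Constant families give a homomorphism $\Gamma\to\cB$, and multiplication by elements of $I$ gives a homomorphism $I^\bN\to\cB$. We usually omit the $\gamma_n$ from the notation.

\begin{lem}\label{section}
Let $U\subset Q$ be tame and finitely presented, and let $G=f^{-1}(U)$. There is a homomorphism $G^\bN\to\cB$ given by
\[ \big(i_n\,w_n(\gamma_1,\dots,\gamma_r)\big)_n\ \longmapsto\ \big(i_n\,w_n(\varphi_1,\dots,\varphi_r)\big)_n . \]
It does not depend on the choice of generators, lifts or words. In particular it is compatible with passage to subgroups of the same kind.
\end{lem}

\begin{proof}
The families on the right are bounded because $U$ is tame. As a monoid, $G$ is generated by $I$ and the $\gamma_b$. Its relations are those which describe conjugation on $I$, and finitely many more of the form $w=iw'$. The former hold for the $\varphi_b$ exactly. By lemma \ref{homotopy}, the latter hold modulo a suitable small invariant submodule $P_1$. Thus $G$ acts on $P/P_1$, and the formula defines a homomorphism independent of the words. To compare two systems of generators and lifts, apply this to their union.
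\end{proof}

\subsection{The group generated by the root subgroups}

Let $\tG$ be the group of units of $\cB$ generated by the images of the groups $f^{-1}(X_\alpha)^\bN$. It contains the constant families, and it contains $I^\bN$ as a normal subgroup. Put
\[ K=\ker(\tG\to\Gamma^\bN). \]
An element of $K$ is represented by a family $(\kappa_n)$ of lifts of the identity, and these are $R$-linear. Reindexing along any map of countably infinite sets preserves $\tG$ and $K$. We shall use this freely.

Fix a tethered subsurface $v_0$ of genus $m$ whose image $S$ carries the first $m$ hyperbolic pairs of the basis. Let $\Gamma(S)\subset\Gamma$ be the mapping class group of $S$. For $\alpha\in\Phi_m$ put
\[ \Gamma_\alpha=f^{-1}(X_\alpha)\cap\Gamma(S). \]
This is an extension of $\ZZ$ by $I_m$, so it is finitely generated.

\begin{prp}\label{central}
The map $\tG\to\Gamma^\bN$ is onto, and $K$ is central in $\tG$. Moreover $K$ lies in the subgroup generated by the $\Gamma_\alpha^\bN$ with $\alpha\in\Phi_m$.
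\end{prp}

\begin{proof}
Surjectivity follows from theorem \ref{tavgen}. The quotient $\tG/I^\bN$ is generated by the groups $X_\alpha^\bN\cong\ZZ^\bN$. Each Steinberg relation among these holds in one of the groups $U_{\alpha\beta}^\bN$. By corollary \ref{roots} and lemma \ref{section} it therefore holds in $\tG/I^\bN$. We obtain surjections
\[ \St(\Phi_g,\ZZ^\bN)\longrightarrow\tG/I^\bN\longrightarrow Q^\bN=\Sp_{2g}(\ZZ^\bN). \]
The group $K$ maps isomorphically to the kernel of the second arrow, and that kernel is the image of $K_2(\Phi_g,\ZZ^\bN)$. By theorem \ref{stein}, $[K,\tG]\subset K\cap I^\bN=1$.

By the same theorem, each $\kappa\in K$ can be written as $i\tau$, where $i\in I^\bN$ and $\tau$ is a product of elements of the $\Gamma_\alpha^\bN$ with $\alpha\in\Phi_m$. Since $\kappa$ maps to $1$ in $\Gamma^\bN$, we have $i\in(I\cap\Gamma(S))^\bN$. This group is contained in each $\Gamma_\alpha^\bN$.
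\end{proof}

Now take $\Gamma$ itself as index set. By the proposition there is a bounded family
\[ (\psi_\gamma)_{\gamma\in\Gamma} \]
representing an element of $\tG$, in which $\psi_\gamma$ is a lift of $\gamma$. Changing one term does not change the class, so we may assume that $\psi_1$ is the identity.

\begin{prp}\label{closure}
Let $P'\subset P$ be a submodule. Suppose that for each $\kappa\in K$ there is a small submodule $P_1$ with $(\kappa_n-1)P\subset P_1+P'$ for all $n$. Then $P=\sum_\gamma\psi_\gamma(P_1+P')$ for some small submodule $P_1$.
\end{prp}

\begin{proof}
Let $s$ be one of the chosen generators of $\Gamma$. The families $(\varphi_s\psi_\gamma)_\gamma$ and $(\psi_{s\gamma})_\gamma$ belong to $\tG$ and have the same image in $\Gamma^\Gamma$. So the first is equivalent to $(\kappa_\gamma\psi_{s\gamma})_\gamma$ for some $\kappa\in K$. By hypothesis there is then a small submodule $P_1$ such that
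\[ \varphi_s\psi_\gamma(p)-\psi_{s\gamma}(p)\in P_1+P'\qquad\text{for all }s,\ \gamma\text{ and }p\in P. \]
We may assume $P_1\supset P_0$. The submodule $\sum_\gamma\psi_\gamma(P_1+P')$ contains $P_1+P'$, so it is invariant under the $\varphi_s$. Apply proposition \ref{generate}.
\end{proof}

\section{The action of the central subgroup}\label{action}

\subsection{Cycles which avoid a subsurface}

We say that a bounded family $(\varphi_n)$ \emph{fixes} a subset $A\subset P$ if the elements $\varphi_n(p)-p$, for all $n$ and all $p\in A$, form a small set. This depends only on the equivalence class. The families which fix $A$ are closed under composition, and every bounded family fixes every small set. We say that $K$ fixes $A$ if each of its elements does. In that case $K$ fixes the submodule generated by $A$, since the $\kappa_n$ are $R$-linear.

\begin{lem}\label{translate}
If $K$ fixes a submodule $A$, then it fixes $\sum_\gamma\psi_\gamma(A)$.
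\end{lem}

\begin{proof}
Let $\kappa\in K$. Regard $(\kappa_n)$ and $(\psi_\gamma)$ as families indexed by $\bN\times\Gamma$. They commute up to equivalence by proposition \ref{central}. For $p\in A$ we have
\[ \kappa_n\psi_\gamma p-\psi_\gamma p=(\kappa_n\psi_\gamma-\psi_\gamma\kappa_n)p+\psi_\gamma(\kappa_np-p). \]
Both terms on the right range over small sets.
\end{proof}

Let $J\cong I_{g-m}$ be the stabilizer of $v_0$ in $I$. It commutes with $\Gamma(S)$, and it is of type $\FP_j$ because $g-m\ge aj$. Choose a free resolution $D_*$ for $J$ which is finitely generated in degrees $\le j$, and a $J$-linear chain map $\iota\colon D_*\to F_*$ over the identity of $\ZZ$. With $Z=\ker(D_j\to D_{j-1})$, put
\[ P_J=R\cdot\iota(Z),\qquad P_*=\sum_\gamma\psi_\gamma(P_J). \]

\begin{prp}\label{local}
The group $K$ fixes $P_*$.
\end{prp}

\begin{proof}
Let $\alpha\in\Phi_m$, and let $\varphi$ run through lifts of a finite set of monoid generators of $\Gamma_\alpha$. Since $\Gamma_\alpha$ commutes with $J$, each $\varphi\iota$ is $J$-linear. By lemma \ref{homotopy} the sets $(\varphi\iota-\iota)(Z)$ are small. As $X_\alpha$ is tame, they lie in a small submodule invariant under the $\varphi$. Modulo this submodule, every word in the $\varphi$ is the identity on $\iota(Z)$.

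Thus $\Gamma_\alpha^\bN$ fixes $\iota(Z)$. By proposition \ref{central}, $K$ fixes $\iota(Z)$ and hence $P_J$. Now use lemma \ref{translate}.
\end{proof}

\subsection{The remaining cycles}

\begin{prp}\label{global}
For each $\kappa\in K$ there is a small submodule $P_1$ such that $(\kappa_n-1)P\subset P_1+P_*$ for all $n$.
\end{prp}

We follow Bieri and Eckmann \cite{BE} in using the right $R$-module $\Lambda=R^\bN$. For $i\le j$ we have $\Lambda\otimes_RF_i=F_i^\bN$. Consequently
\[ H_j(I;\Lambda)=P^\bN\big/\{\text{sequences whose terms form a small set}\}. \]
If a subgroup $L\subset I$ is of type $\FP_k$, then $H_q(L;-)$ commutes with products for $q<k$. So $H_0(L;\Lambda)=\ZZ[I/L]^\bN$, and $H_q(L;\Lambda)=0$ for $0<q<k$.

Let $\cT\subset\cT_m$ be the full subcomplex on the tethered subsurfaces whose homology is orthogonal to $H_1(S)$. It is $j$-connected by theorem \ref{putman} with $r=2m$. Choose an $R$-linear chain map $\theta\colon F_*\to C_*(\cT)$ over the identity of $\ZZ$, defined in degrees $\le j+1$. It induces
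\[ \theta_*\colon H_j(I;\Lambda)\longrightarrow H_j(\Lambda\otimes_RC_*(\cT)). \]

\begin{lem}\label{kernel}
Every class in the kernel of $\theta_*$ is represented by a sequence in $P_*$.
\end{lem}

\begin{proof}
The map $\theta_*$ is an edge homomorphism in the spectral sequence
\[ E^1_{p,q}=\bigoplus_{\sigma\in\cT_p/I}H_q(I_\sigma;\Lambda)\ \Longrightarrow\ H^I_{p+q}(\cT;\Lambda), \]
whose abutment in degree $j$ is $H_j(I;\Lambda)$. Here $I_\sigma\cong I_{g-(p+1)m}$. Suppose that $p+q=j$ and $0<q<j$. Then $p\ge1$, and
\[ g-(p+1)m\ge a(j+1)-ap=a(q+1). \]
So $I_\sigma$ is of type $\FP_{q+1}$ by the inductive hypothesis, and $E^1_{p,q}=0$. Therefore the kernel of $\theta_*$ is the sum of the images of the groups $H_j(I_v;\Lambda)$, where $v$ runs through the vertices.

Write $v=\gamma v_0$, so that $I_v=\gamma J\gamma^{-1}$. Then $D_*$ is also a resolution for $I_v$, with comparison map $\psi_\gamma\iota$. The $j$-cycles of $\Lambda\otimes_{I_v}D_*$ are the sequences in $R\otimes_{I_v}Z$. They map to sequences in $\psi_\gamma(P_J)\subset P_*$.
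\end{proof}

\begin{lem}\label{invariant}
For $\kappa\in K$ and any sequence $(p_n)$ in $P$, the class of $(\kappa_np_n-p_n)$ lies in the kernel of $\theta_*$.
\end{lem}

\begin{proof}
For $p\le j+1$ the stabilizers in $I$ of the $p$-simplices are finitely generated, since $g-(j+2)m\ge3$. So in these degrees $\Lambda\otimes_RC_p(\cT)$ consists of the sequences of chains supported on a common finite set of $I$-orbits.

The group $\Gamma(S)$ acts on $\cT$, and \emph{it preserves each $I$-orbit of simplices}. Indeed, by section \ref{tethers} the image in $Q$ of the stabilizer $\Gamma_\sigma$ contains the symplectic group of $H_1(S)$. Hence $\Gamma(S)\subset I\cdot\Gamma_\sigma$.

By proposition \ref{central} and lemma \ref{section}, we may represent $\kappa$ so that each $\kappa_n$ is a word in a fixed finite set of lifts of elements of $\Gamma(S)$. Let $\varphi$ be one of these, a lift of $\gamma$. The maps $\theta\varphi$ and $\gamma\theta$ are $\gamma$-linear chain maps over the identity of $\ZZ$. Since $\cT$ is $j$-connected, their difference on $P$ is $\partial h$ for some $\gamma$-linear $h\colon F_j\to C_{j+1}(\cT)$.

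The images of these finitely many maps $h$ are supported on a finite set of $I$-orbits. Let $B$ be the group of boundaries of chains supported on that set. Then $B$ is invariant under $\Gamma(S)$. So the congruence
\[ \theta\varphi(p)\equiv\gamma\theta(p)\pmod B,\qquad p\in P, \]
extends from the chosen lifts to all words in them. As $\kappa_n$ is a lift of the identity, $\theta(\kappa_np_n-p_n)\in B$ for every $n$. This sequence is therefore a boundary in $\Lambda\otimes_RC_*(\cT)$.
\end{proof}

\begin{proof}[Proof of proposition \ref{global}]
If the statement fails, then for each $l\ge1$ there are $n(l)$ and $p_l\in P$ with
\[ \kappa_{n(l)}p_l-p_l\notin P^l+P_*. \]
The reindexed family $(\kappa_{n(l)})_l$ belongs to $K$. By lemmas \ref{invariant} and \ref{kernel}, all the elements $\kappa_{n(l)}p_l-p_l$ lie in the sum of $P_*$ and a single finitely generated submodule. This is a contradiction for large $l$.
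\end{proof}

\subsection{Proof of theorem \ref{main}}

Propositions \ref{global} and \ref{closure} give
\[ P=\sum_\gamma\psi_\gamma(P_1)+\sum_\gamma\psi_\gamma(P_*) \]
with $P_1$ small. The first summand is small, because $(\psi_\gamma)$ is bounded. The second is fixed by $K$, according to proposition \ref{local} and lemma \ref{translate}. Hence $K$ fixes all of $P$.

This says that the hypothesis of proposition \ref{closure} holds with $P'=0$. We conclude that $P=\sum_\gamma\psi_\gamma(P_2)$ for some small $P_2$. So $P$ is small, which means that it is finitely generated. Thus $I$ is of type $\FP_{j+1}$, and the induction is complete. \qed

\section{The lower central series}\label{series}

\subsection{Novikov homology}

For a group $G$ and a nonzero homomorphism $\chi\colon G\to\RR$, let $M_\chi$ be the Novikov ring. It consists of the formal integral combinations of elements of $G$ which, for each $t$, have only finitely many terms with $\chi\le t$. If $\chi(z)\ne0$, then $1-z$ is a unit in $M_\chi$.

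\begin{thm}[Bieri--Renz \cite{BR}, Sikorav; see \cite{Bieri}]\label{bnsr}
Let $G$ be of type $\FP_k$ and let $G'$ be a normal subgroup with $G/G'$ abelian. Suppose that $H_q(G;M_\chi)=0$ for all $q\le k$ and all nonzero $\chi$ which vanish on $G'$. Then $G'$ is of type $\FP_k$.
\end{thm}

\begin{lem}\label{product}
Suppose that $L\subset G$ has a normal subgroup $L_0\times\cdots\times L_k$, and that $\chi$ is nonzero on each $L_i$. Then $H_q(L;M_\chi)=0$ for $q\le k$.
\end{lem}

\begin{proof}
It is enough to treat the product, and we use induction on the number of factors. Choose $z\in L_k$ with $\chi(z)\ne0$. Since $z$ commutes with the other factors, $1-z$ acts invertibly on the groups $H_q(L_0\times\cdots\times L_{k-1};M_\chi)$. These groups therefore have no $L_k$-coinvariants, and by induction they vanish for $q<k$. Apply the Hochschild--Serre spectral sequence.
\end{proof}

\subsection{Proof of theorem \ref{johnson}}

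Let $g\ge ack^2$. Subgroups of $I/I^{(c)}$ are finitely generated nilpotent groups, hence of type $\FP_\infty$. So it is enough to show that $I^{(b)}$ is of type $\FP_k$ for $b\le c$. For $b=1$ this is theorem \ref{main}. Suppose that $b<c$ and that $G=I^{(b)}$ is of type $\FP_k$. We verify the hypothesis of theorem \ref{bnsr} for $G'=I^{(b+1)}$.

By a \emph{block} we mean an isotopy class of subsurfaces of genus $3c$ with one boundary circle, without parametrization or tether. Let $\cY$ be the complex whose vertices are the ordered $(k+1)$-tuples of disjoint blocks, and whose simplices are the collections of mutually disjoint tuples. The group $G$ fixes the vertices of any simplex that it stabilizes, because disjoint blocks carry different summands of $H$.

Put $h=3c(k+1)$ and fix $k+1$ disjoint blocks in $\Sigma_h$. This gives an equivariant simplicial map $\cT_h\to\cY$. Since $a\ge180$, the complex $\cT_h$ is $k$-connected by theorem \ref{putman}.

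Take a free resolution for $G$ which is finitely generated in degrees $\le k$. In those degrees it admits an equivariant chain map, over the identity of $\ZZ$, to the chains of $EG\times\cT_h$. Compose this with the map to $EG\times\cY$. The image lies in the chains of $EG\times\cY_0$, for some subcomplex $\cY_0$ with finitely many $G$-orbits of simplices. Consequently
\begin{equation}\label{onto}
H_q^G(\cY_0;M)\longrightarrow H_q(G;M)\quad\text{is onto for }q\le k\text{ and every }M.
\end{equation}
Let $B_1,\dots,B_N$ represent the $G$-orbits of blocks which occur in $\cY_0$.

Now let $\chi$ be a nonzero character of $G$ which vanishes on $G'$. By Johnson's calculation \cite{J3}, $H_1(I;\RR)\cong\bigwedge^3H_\RR$ as $Q$-modules. Under this isomorphism the Torelli group of a block $B$ spans $\bigwedge^3H_1(B;\RR)$. Evaluating $\chi$ on $b$-fold commutators gives a nonzero $b$-linear form $\chi'$ on $\bigwedge^3H_\RR$. If $\chi'$ is nonzero on $\bigwedge^3H_1(B;\RR)$, then $\chi$ is nonzero on $G\cap\Gamma(B)$.

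The form $\chi'$ is nonzero on some $b$-tuple of basis trivectors. These involve at most $3b\le3c$ hyperbolic pairs. So for each $l$, the condition that $s\chi'$ be nonzero on $\bigwedge^3H_1(B_l;\RR)$ defines a nonempty Zariski open set of elements $s$ of the symplectic group. That group is irreducible and $Q$ is Zariski dense in it. Hence some $s\in Q$ satisfies all $N$ conditions.

Replacing $\chi$ by its conjugate under an element of $\Gamma$ does not affect the vanishing of Novikov homology. We may therefore assume that $\chi$ is nonzero on $G\cap\Gamma(B)$ for every block $B$ occurring in $\cY_0$.

Consider a simplex of $\cY_0$ and the $k+1$ blocks $B$ of one of its vertices. The product of the groups $G\cap\Gamma(B)$ is a normal subgroup of the stabilizer of the simplex in $G$. By lemma \ref{product}, that stabilizer has no homology with coefficients in $M_\chi$ in degrees $\le k$. It follows that $H_q^G(\cY_0;M_\chi)=0$ for $q\le k$. By (\ref{onto}), $H_q(G;M_\chi)=0$ in the same range, as required. \qed

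\end{document}
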